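\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\DD}{{\bf D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Legendrians which return only once]{Legendrian submanifolds which return only once under the Reeb flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The chord problem asks whether a Reeb flow must bring a closed Legendrian submanifold back to meet itself. We show that in high dimensions no contact structure forces this to happen more than once. Every closed contact manifold of large dimension carries a contact form and a simply connected Legendrian, a product of four spheres, all of whose chords have the same length. On the standard sphere this is the least that Mohnke's theorem allows. Legendrians without long chords also occur on strictly convex hypersurfaces arbitrarily close to the round sphere. If the contact structure is overtwisted then the remaining chords can be removed, so that the chord conjecture fails on every overtwisted manifold of large dimension.
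\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a closed connected manifold $M$ of dimension $2n+1$ with a cooriented contact structure $\xi$. Each contact form $\lambda$ with kernel $\xi$ has a Reeb vector field $X_\lambda$, which spans the kernel of $d\lambda$ and satisfies $\lambda(X_\lambda)=1$. We write $\Phi_t$ for its flow. A Legendrian is an embedded $n$--dimensional submanifold $\LL$ on which $\lambda$ vanishes. A chord of length $T>0$ is a trajectory $x:[0,T]\to M$ of $X_\lambda$ with both ends on $\LL$. The case $x(0)=x(T)$, which is excluded in \cite{Abbas}, counts as a chord here. This makes the results below stronger.

Arnold's chord conjecture \cite{Arnold}, in its general form, predicts a chord for every closed Legendrian and every contact form. K.~Mohnke \cite{Mohnke} proved it for the standard spheres. C.~Abbas \cite{Abbas} began an approach to general three--manifolds by pseudoholomorphic strips, and M.~Hutchings and C.~Taubes \cite{HT} settled the three--dimensional case. Further classes of manifolds and Legendrians are treated in \cite{Zhou,BCS,BC,GZ,Shelukhin}. In dimension three one even has infinitely many chords, by combining \cite{CHR} and \cite{Edtmair}.

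A Reeb flow preserves a volume form, so every neighborhood of $\LL$ meets itself again at arbitrarily late times. It is natural to expect the same of $\LL$, at least on the standard sphere. This is the contact version of the Lagrangian Poincar\'e recurrence conjecture of V.~Ginzburg and C.~Viterbo, see \cite{GG}. The counterexamples to that conjecture in \cite{BS,Schmitz} are tori with irrational periods, and such tori do not lift to closed Legendrians.

We show that the expectation is wrong for every contact structure in high dimensions. For $n\ge265$ let
\[
\Sigma^n:=S^3\times S^{31}\times S^{31}\times S^{n-65}.
\]

\begin{theorem}\label{once}
Let $(M,\xi)$ be any closed contact manifold of dimension $2n+1$ with $n\ge265$. There are a contact form for $\xi$ and a Legendrian $\LL$ diffeomorphic to $\Sigma^n$ such that $\Phi_T(\LL)\cap\LL\neq\emptyset$ for exactly one number $T>0$.
\end{theorem}

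On the standard sphere there is always at least one such $T$ by \cite{Mohnke}. Neither convexity nor closeness to a periodic flow restores recurrence:

\begin{theorem}\label{convex}
Let $\lambda_0$ be the round contact form on $S^{2n+1}$, $n\ge265$. There are a Legendrian $\LL\cong\Sigma^n$ and a smooth function $H\ge0$ on $S^{2n+1}$ such that, for each $\eps>0$, the chords of $\LL$ for the form $\lambda_0/(1+\eps H)$ have bounded length.
\end{theorem}

For small $\eps$ these forms come from strictly convex hypersurfaces in $\R^{2n+2}$. For overtwisted structures in the sense of \cite{BEM} we can dispose of the last return as well.

\begin{theorem}\label{never}
Let $(M,\xi)$ be any closed overtwisted contact manifold of dimension $2n+1$ with $n\ge265$. There are a contact form for $\xi$ and a Legendrian $\LL\cong\Sigma^n$ without chords.
\end{theorem}

If the topology of $\LL$ is not prescribed then theorems \ref{once} and \ref{never} hold for $n\ge45$. We have not tried to optimize these numbers. Theorem \ref{never} is incompatible with the chord conjecture in full generality, of which proofs have been announced in the preprints \cite{Ma,Oh}. Our method does not decide the conjecture for fillable manifolds, for Legendrian spheres or in low dimensions, and it says nothing about the Weinstein conjecture.

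The difficulty is that all the Legendrians $\Phi_t(\LL)$ lie in one compact manifold. For dimensional reasons general position does not keep them apart, so there must be a special reason for each near return to miss. In section \ref{arith} this reason is arithmetic: a return would produce a null vector of an anisotropic Hermitian form. The result is a Reeb flow with bounded orbits into which the flow of $dt+y\,d\theta$ injects, after multiplication with a closed manifold. In section \ref{first} we obtain from it a Legendrian without chords, whose fundamental group is large. Section \ref{topology} replaces it by a product of spheres. There the flow is handed over from one copy of the example to a second copy which is null homotopic. In section \ref{embedding} we embed the result into a given contact manifold.

Several ingredients have well--known ancestors. Subgroups stabilizing a rational subspace give the geometric cycles of \cite{MR}. Part of our contact form is modelled on McDuff's Liouville form \cite{McDuff}. The torus in section \ref{first} is an elementary relative of the displaceable exact Lagrangians of E.~Murphy \cite{Murphy} and G.~Dimitroglou Rizell \cite{DR}. Section \ref{topology} combines the Eilenberg swindle with overlapping product structures like those of Cheeger and Gromov \cite{CG}.

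\section{An arithmetic Reeb flow}\label{arith}

The aim of this section is the following statement.

\begin{proposition}\label{unwrap}
There are a closed manifold $Z$ of dimension $16$ with a flow $\Phi_t$, a closed connected manifold $X$ of dimension $8$, a cube
\[
I=\{(y,\nu,\rho)\in\R^3\,:\,|y-1|,|\nu|,|\rho|<2\delta\}
\]
and a contact form $\alpha$ on $Z\times I$ with these properties:
\begin{itemize}
\item The Reeb flow of $\alpha$ is $\Phi_t\times\mathrm{Id}$.
\item There is an injective immersion $\Psi:X\times(-1,1)\times\R\to Z$ with $\Phi_T\Psi(x,\theta,t)=\Psi(x,\theta,t+T)$.
\item The map $(x,\theta,t,y)\mapsto(\Psi(x,\theta,t),y,0,0)$ pulls $\alpha$ back to $dt+y\,d\theta$.
\end{itemize}
\end{proposition}

\subsection{The lattice}
Let $c$ be a root of $c^3+c^2-2c-1$. Its conjugates are $c_1\approx-1.80$, $c_2\approx-0.45$ and $c_3\approx1.25$. Put $E=\Q(c,i)$ and ${\mathcal O}=\Z[c,i]$, and equip $E^3$ with the Hermitian form
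\[
\la z,z'\ra=z_1\bar z_1'+(c+1)\,z_2\bar z_2'+c(c+1)\,z_3\bar z_3'.
\]
The embeddings $E\to\C$ with $c\mapsto c_j$, $i\mapsto i$ give three forms on $\C^3$. Their signs are
\[
(+,-,+),\qquad(+,+,-),\qquad(+,+,+).
\]
Since the third is definite, $\la z,z\ra\ne0$ for all nonzero $z\in E^3$.

Let $G_j$ be the special unitary group of the $j$--th form. Let $w$ be the third basis vector, $H_j\subset G_j$ its stabilizer, and let $\Pi\subset E^3$ and $\Pi_j\subset\C^3$ be the planes $\{z_3=0\}$. Define
\[
\Gamma:=\{\gamma\in \mathrm{SL}_3({\mathcal O})\,:\,\gamma\mbox{ is an isometry},\ \gamma\equiv\mathrm{Id}\bmod3\},\qquad
\Gamma_0:=\{\gamma\in\Gamma\,:\,\gamma w=w\}.
\]
We use the compactness theorem of \cite{BHC,MT} in the following form. If a Hermitian form over $E$ is definite at one real place of $\Q(c)$, then every congruence subgroup of its special unitary group is a cocompact lattice in the product of the special unitary groups at all real places. Compact factors may be omitted. Hence $\Gamma\subset G_1\times G_2$ and $\Gamma_0\subset H_1\times H_2$ are cocompact lattices. We set
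\[
Z:=\Gamma\backslash(G_1\times G_2).
\]

\begin{lemma}\label{null}
If $\gamma\in\Gamma$, acting through $G_1$, maps a nonzero null vector of $\Pi_1$ into $\Pi_1$, then $\gamma\in\Gamma_0$.
\end{lemma}
{\bf Proof:}\\
The space $\Pi_1\cap\gamma\Pi_1$ is spanned by the image of $\Pi\cap\gamma\Pi$. If it were a line, it would be spanned by some $z\in E^3$ which is null for the first form. Then $\la z,z\ra=0$ in $E$, which is impossible. Therefore $\gamma\Pi=\Pi$, and $\gamma w=aw$ with $a\in1+3{\mathcal O}$ and $a\bar a=1$. All conjugates of the algebraic integer $(a-1)/3$ have modulus at most $2/3$, so it is zero.\qed

\subsection{The contact form}
Let $j\in\{1,2\}$. A frame is a basis $(e,u,f)$ of $\C^3$ with
\[
\la e,f\ra=\la u,u\ra=1,\qquad\la e,e\ra=\la f,f\ra=\la e,u\ra=\la f,u\ra=0 .
\]
Let $w_1,w_2$ be the positive multiples of $w$ with $\la w_1,w_1\ra=1$ for the first form and $\la w_2,w_2\ra=-1$ for the second. We identify $G_j$ with the orbit of a reference frame. For $j=1$ we take a frame $(e_0,w_1,f_0)$ with $e_0,f_0\in\Pi_1$. For $j=2$ we take
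\[
\Big(\frac{v_0+w_2}{\sqrt2},\ u_0,\ \frac{v_0-w_2}{\sqrt2}\Big),
\]
where $v_0,u_0$ is an orthonormal basis of $\Pi_2$. The real forms
\[
A=\im\la du,u\ra,\quad B=\im\la de,e\ra,\quad C=\im\la df,f\ra,\quad D=\re\la de,f\ra
\]
and the real and imaginary parts of $\varphi=\la de,u\ra$ and $\psi=\la df,u\ra$ are a left invariant coframe. Indeed, the determinant of the frame is constant, so with $\eta=D-\frac i2A$ we have
\[
de=\eta\,e+\varphi\,u+iB\,f,\quad du=-\bar\psi\,e+iA\,u-\bar\varphi\,f,\quad df=iC\,e+\psi\,u-\bar\eta\,f .
\]
The coefficients of $e$ and $f$ in $d(de)=0$ give
\[
dA=2\im(\varphi\wedge\bar\psi),\quad dB=2D\wedge B+i\varphi\wedge\bar\varphi,\quad dD=-\re(\varphi\wedge\bar\psi)-B\wedge C.
\]
Indicating the factor by an index, we define on $Z\times\R^3$
\[
\alpha:=y\,(A_1-B_1)+\nu\,C_1+D_2+\rho\,A_2 .
\]
At $\nu=\rho=0$ we obtain
\begin{eqnarray}\label{dalpha}
d\alpha&=&dy\wedge(A_1-B_1)+d\nu\wedge C_1-2y\,D_1\wedge B_1\nonumber\\
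&&+\,y\,\big(2\im(\varphi_1\wedge\bar\psi_1)-i\varphi_1\wedge\bar\varphi_1\big)\\
&&+\,d\rho\wedge A_2-B_2\wedge C_2-\re(\varphi_2\wedge\bar\psi_2).\nonumber
\end{eqnarray}
For $y>0$ this has rank $18$ and does not involve $D_2$, so $\alpha\wedge(d\alpha)^9\neq0$. By left invariance $\alpha$ is a contact form on $Z\times I$ if $\delta$ is small. The flow
\[
\Phi_t(e,u,f):=(\exp(t)\,e,\ u,\ \exp(-t)\,f)
\]
on $G_2$ commutes with left translations and preserves $A_2$ and $D_2$. On its generator $D_2$ equals $1$ and the rest of the coframe vanishes. It is therefore the Reeb flow.

\subsection{Proof of proposition \ref{unwrap}}
Let $X_1\subset G_1$ consist of the frames
\[
h\cdot\big(e_0,\ w_1+\zeta e_0,\ f_0-\bar\zeta w_1-\tfrac12e_0\big),\qquad h\in H_1,\ \zeta\in\C,\ |\zeta|=1 .
\]
This is an embedded copy of $H_1\times S^1$. On $X_1$ the vector $e$ is a null vector of $\Pi_1$, and $u=w_1+\zeta e$. Hence
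\begin{equation}\label{AB}
A=\im\la d(\zeta e),\zeta e\ra=\im\la de,e\ra=B\quad\mbox{on }X_1.
\end{equation}
Let $X_2\subset G_2$ be the stabilizer of $\Pi_2$, a copy of $\mathrm{U}(2)$. Its frames have $e=(v+z)/\sqrt2$ and $f=(v-z)/\sqrt2$, where $v\in\Pi_2$ and $z\in\C w_2$ have constant norms. Then $2\la de,f\ra=\la dv,v\ra-\la dz,z\ra$ is imaginary, so that
\begin{equation}\label{D}
D=0\quad\mbox{on }X_2.
\end{equation}
The manifold $X:=\Gamma_0\backslash(X_1\times X_2)$ is closed, connected and of dimension $8$. Put
\[
R_\theta(e,u,f):=(\exp(-i\theta/2)\,e,\ \exp(i\theta)\,u,\ \exp(-i\theta/2)\,f),
\]
\[
\Psi([x_1,x_2],\theta,t):=[R_\theta x_1,\Phi_tx_2]\in Z.
\]
Applying $R_\theta$ with variable $\theta$ adds $d\theta$ to $A$ and leaves $B$ unchanged. Applying $\Phi_t$ adds $dt$ to $D$. With (\ref{AB}) and (\ref{D}) this gives the asserted pull-back of $\alpha$.

The parameters can be read off from the frames. We have $\la u,w_1\ra=\exp(i\theta)$ for $R_\theta x_1$, and $|\la e,w_2\ra|=\exp(t)/\sqrt2$ for $\Phi_tx_2$. Thus $\Psi$ is covered by an injective immersion of $X_1\times X_2\times(-1,1)\times\R$ into $G_1\times G_2$. Suppose that $\gamma\in\Gamma$ takes one point of the image to another. The first vectors of the two frames in $G_1$ are null vectors of $\Pi_1$, so $\gamma\in\Gamma_0$ by lemma \ref{null}. This proves that $\Psi$ is injective.\qed

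\section{A Legendrian with bounded orbit and without chords}\label{first}

The following notion collects what we will need in section \ref{embedding}.

\begin{definition}\label{model}
A model for a closed connected manifold $P$ consists of a manifold $N$, not necessarily compact, a contact form $\alpha$ on $N$, a Legendrian embedding $P\subset N$ and a compact set $K\supset P$, such that:
\begin{enumerate}
\item The Reeb flow is complete on $K$ and preserves $K$, and $P$ has no chords.
\item There is a function $\nu:N\to\R$ with $\nu=0$ and $d\nu\ne0$ at all points of $K$.
\item The complex vector bundle $\xi=\ker\alpha$ is stably trivial.
\end{enumerate}
\end{definition}

By a stable trivialization we mean a trivialization after addition of a trivial bundle, taken up to homotopy. Note that $\xi|_P\cong TP\otimes\C$.

\begin{proposition}\label{P0}
The ten--dimensional manifold $P_0:=X\times T^2$ has a model. In this model $\xi$ has a trivialization whose restriction to $P_0$ is homotopic to the complexification of a framing of $TP_0$.
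\end{proposition}

\subsection{Separating the sheets of a torus}
Let $(q,p)$ be coordinates on $T^*S^1$, with $q\in\R/2\pi\Z$. We use the contact form $\alpha-p\,dq$ on $Z\times I\times T^*S^1$, and we write $y=1+\delta s$ with $|s|<2$. For $|s|\le1$ define
\[
g(s,q):=1+\tfrac1{10}\big((4s^2-2)\sin q-\tfrac14\sin2q\big),\qquad F:=(1-s^2)^{3/2}g .
\]
Then $g>\frac34$. With $\mu(s,q):=4s^2-2-\cos q$ we compute
\begin{eqnarray}
\partial_qF&=&\tfrac1{10}(1-s^2)^{3/2}\big(\mu\cos q+\tfrac12\big),\label{Fq}\\
\partial_sF&=&s\,(1-s^2)^{1/2}\big(-3g+\tfrac45(1-s^2)\sin q\big).\label{Fs}
\end{eqnarray}
The last bracket is negative. On the torus with angles $(\tau,q)$ we put
\[
s=\sin\tau,\quad\theta=\pm\eps\delta^{-1}\partial_sF,\quad p=\pm\eps\,\partial_qF,\quad t=\pm\eps F-y\theta,
\]
where $\pm$ is the sign of $\cos\tau$ and $\eps>0$ is so small that $|\theta|<1$. These functions are smooth, since $\pm(1-s^2)^{1/2}=\cos\tau$. They satisfy $dt+y\,d\theta-p\,dq=0$. The map $(\tau,q)\mapsto(s,\theta,q)$ is an immersion because $\partial_\tau\theta\ne0$ where $\cos\tau=0$.

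This torus has chords over $s=0$. We remove them by changing the space $\Omega=(-2,2)\times T^*S^1$ of the variables $(s,q,p)$, which are constant along the Reeb flow. Consider its open subsets
\[
U_0=\{\mu>0\},\qquad U_\pm=\{\mu<-\tfrac14\}\cup\{\mu<\tfrac14,\ \pm p>0\}.
\]
Let $\tilde\Omega$ be obtained from their disjoint union by gluing $U_\pm$ to $U_0$ along $U_\pm\cap U_0$. There is a local diffeomorphism $\tilde\Omega\to\Omega$. Two distinct points with the same image lie in the two disjoint copies of the open set $U_+\cap U_-=\{\mu<-\frac14\}$. Hence $\tilde\Omega$ is Hausdorff.

The map $(s,q,p):T^2\to\Omega$ lifts to a map $\sigma:T^2\to\tilde\Omega$. We send the points with $\mu>0$ to $U_0$. The points with $\mu<\frac14$ have $\cos\tau\ne0$, and we send them to $U_\pm$ according to the sign of $\cos\tau$. This is allowed because $\partial_qF>0$ for $|\mu|\le\frac14$, by (\ref{Fq}).

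Let $N_0:=Z\times\{|\nu|,|\rho|<2\delta\}\times\tilde\Omega$, with the pull-back of $\alpha-p\,dq$. The Reeb flow is still $\Phi_t$. We have a Legendrian immersion
\[
\iota:P_0\longrightarrow N_0,\qquad\iota(x,\tau,q)=\big(\Psi(x,\theta,t),\,0,\,0,\,\sigma(\tau,q)\big).
\]
Assume that $\Phi_T\iota(x,\tau,q)=\iota(x',\tau',q')$ with $T\in\R$. Since $\Psi$ is injective we get
\[
x=x',\qquad\theta=\theta',\qquad t+T=t',\qquad\sigma(\tau,q)=\sigma(\tau',q').
\]
In particular $s=s'$ and $q=q'$. If $\tau\ne\tau'$ then $\cos\tau'=-\cos\tau\neq0$ and $\theta'=-\theta$. So $\theta=0$, and (\ref{Fs}) gives $s=0$ and $\mu\le-1$. But there $\sigma$ sends the two points to different sheets. Therefore $\tau=\tau'$ and $T=0$.

We have shown that $\iota$ is an embedding without chords. Conditions (1) and (2) of definition \ref{model} hold with $K=Z\times\{(0,0)\}\times\sigma(T^2)$ and the coordinate $\nu$.

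\subsection{The Gauss map}
We identify $\xi$ with the quotient of $TN_0$ by the Reeb direction. The invariant forms other than $D_2$, together with $dy,d\nu,d\rho,dq,dp$, are a coframe of this quotient. In it the symplectic form depends only on the point of the cube $I$. This trivializes $\xi$. It remains to show that the Gauss map from $P_0$ to the Lagrangian Grassmannian is null homotopic.

The tangent space of $P_0$ is the sum of $d\Psi(T_xX)$ and a Lagrangian plane in the variables $(\theta,y,q,p)$. Deforming $g$ linearly to $1$ deforms the torus, through Lagrangian immersions, to the product of a figure eight curve and the zero section of $T^*S^1$. The Gauss map of this product is null homotopic. After also deforming $(\theta,t,y)$ to $(0,0,1)$ we are left with the map
\[
x\longmapsto T_xX\oplus\R\partial_y\oplus\R\partial_q .
\]
The tangent space of $X_2$ is constant in the invariant coframe. On $X_1$ the identity $u=w_1+\zeta e$ gives $\varphi=i\bar\zeta B$ and $-\bar\psi=\la du,f\ra=d\zeta+\zeta\eta$. Hence $TX_1$ is defined by the four real equations
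\[
A=B,\qquad\zeta\varphi=iB,\qquad\re(\zeta\psi)=-D .
\]
So our map depends only on $\zeta\in S^1$. It is the orbit of one Lagrangian subspace under the linear maps $(\varphi_1,\psi_1)\mapsto(\bar\zeta\varphi_1,\bar\zeta\psi_1)$. These act symplectically on the four--dimensional block in the second line of (\ref{dalpha}), and they preserve its Lagrangian plane $\{\varphi_1=0\}$. Such a loop has Maslov index zero and is contractible. This completes the proof of proposition \ref{P0}.\qed

\section{Simplifying the topology of the Legendrian}\label{topology}

The lattice $\Gamma_0$ was essential for the construction of $P_0$. We now show that no trace of it needs to remain in the Legendrian.

\begin{proposition}\label{spheres}
The manifolds $S^1\times S^{31}$ and $S^3\times S^{31}\times S^{31}$ have models.
\end{proposition}

\subsection{Handing over the flow}
Let $P$ have a model. A stable trivialization of $\xi$ induces one of $TP\otimes\C$. Let $Y$ be a closed manifold, possibly a point, with a stable trivialization of $TY\otimes\C$. Let $V$ be a compact manifold whose boundary consists of two copies $(P\times Y)_\pm$ of $P\times Y$. We form a closed manifold $P'$ from $P\times V$ by the identification
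\begin{equation}\label{swap}
\big(x_1,(x_2,b)_+\big)\sim\big(x_2,(x_1,b)_-\big),\qquad x_1,x_2\in P,\ b\in Y.
\end{equation}

\begin{lemma}\label{glue}
Assume that $P'$ is connected and that the product trivializations on $\partial V$ extend to a stable trivialization of $TV\otimes\C$. Then $P'$ has a model $N'$. If $V$ is connected, there is a map $N'\to S^1$ which maps $\pi_1(P')$ onto $\pi_1(S^1)$.
\end{lemma}
{\bf Proof:}\\
Let $(N,\alpha,K,\nu)$ be the model for $P$, and let $\lambda_Y$ be the canonical form on $T^*Y$. Write the collars of $V$ as $(0,1]\times P\times Y$, with first coordinate $r$. Let $\hat V$ be obtained by prolonging them to $r<2$.

{\bf Step 1: Thickening $V$.} Let $E_\pm$ be two copies of $(\frac14,2)\times N\times T^*Y$ with the Liouville form $\beta=r(\alpha+\lambda_Y)$. By the Legendrian neighborhood theorem \cite{Geiges}, the form $\alpha+\lambda_Y$ is the form $dz+p\,dq$ of $J^1(P\times Y)$ near $P\times Y$. The substitution $p_r=-z$, $p_q=rp$ identifies a neighborhood of the collar with a neighborhood of the zero section in its cotangent bundle. Under this identification
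\[
\beta=p_r\,dr+p_q\,dq-d(r\,p_r).
\]
Extend $r\partial_r$ from $\{r>\frac15\}$ to a vector field on $V$. This extends the function $rp_r$, and hence $\beta$, to $T^*V$.

Let $U$ be a thin open disk bundle in the cotangent bundle of $V\setminus\{r\ge\frac13\}$. Glue it to $E_+\sqcup E_-$ over $\frac14<r<\frac13$. The gluing map extends continuously over $\frac15<r<\frac13$ and preserves $r$. Its graph is therefore closed in $U\times(E_+\sqcup E_-)$, and the result is Hausdorff. We obtain an exact symplectic manifold $(W,\beta)$ containing $\hat V$ as a Lagrangian submanifold on which $\beta$ vanishes. Moreover, $\hat V\cap E_\pm=(\frac14,2)\times P\times Y$.

{\bf Step 2: The contact manifold.} The form $\gamma=\alpha+\beta$ is a contact form on $N\times W$, and $P\times\hat V$ is Legendrian. On $N\times E_\pm$ we have $\gamma=\alpha_1+r\alpha_2+r\lambda_Y$, where the index refers to the two factors $N$. Identify the parts $\{r>\frac12\}$ of $N\times E_+$ and $N\times E_-$ by
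\[
(x_1,r,x_2,b,p)\longmapsto(x_2,1/r,x_1,b,rp),\qquad(b,p)\in T^*Y .
\]
This map pulls $\gamma$ back to $\gamma/r$. The quotient $N'$ is Hausdorff, because $r\to\frac12$ on one side means $r\to2$ on the other. The image of $P\times\hat V$ in $N'$ is $P'$.

Choose a smooth function $\chi\ge0$ with $\chi=1$ on $(0,1]$ and $\chi=0$ on $[\frac32,\infty)$, and put
\[
h(r):=\chi(r)+r\,\chi(1/r).
\]
Then $h>0$, $h(r)=r\,h(1/r)$, and $h=1$ for $r\le\frac23$. We extend $h$ by $1$ to $W$. The form $\gamma/h$ descends to a contact form on $N'$.

{\bf Step 3: The flow.} Let $X^{(1)},X^{(2)}$ be the Reeb fields of the two factors $N$. On $N\times E_\pm$ the vector field
\[
(h-rh')\,X^{(1)}+h'\,X^{(2)}
\]
has value $h$ on $\gamma$, its contraction with $d\gamma$ is $-dh$, and it preserves $r$. So it is the Reeb field of $\gamma/h$. Elsewhere the Reeb field is $X^{(1)}$. The two coefficients are constant along each trajectory, and they do not both vanish since $h>0$. A chord of $P'$ would thus give a chord of $P$ in one of the factors, possibly traversed backwards. Hence $P'$ has no chords.

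Let $K'$ be the image of $K\times(V\setminus\{r>\frac12\})$ together with the two sets $K\times[\frac12,1]\times K\times Y$. It is compact and invariant, and it contains $P'$. For condition (2) we take the function which equals $\chi(r)\nu(x_1)+\chi(1/r)\nu(x_2)$ on $N\times E_\pm$ and $\nu(x_1)$ elsewhere.

{\bf Step 4: The trivialization.} On $N\times W$ the contact structure is isomorphic to $\xi\oplus TW$. The bundle $TW$ is $\C\oplus\xi\oplus(TY\otimes\C)$ on $E_\pm$ and $TV\otimes\C$ on $U$. By assumption the stable trivializations of these fit together. The overlap in step 2 retracts onto $\{r=1,\ p=0\}$. There the transition map exchanges the two copies of $\xi$ and changes the sign of the summand $\C$. This is a constant unitary matrix, which can be joined to the identity. So condition (3) holds.

Finally, take a map $N'\to S^1$ which is constant outside the overlap and winds once around as $r$ runs from $\frac12$ to $2$ in $E_+$. If $V$ is connected then some loop in $P'$ crosses the overlap exactly once.\qed

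\subsection{Proof of proposition \ref{spheres}}
Let $P=P_0$, with the framing from proposition \ref{P0}. Embed $P$ into $\R^{22}\subset S^{22}$. The normal bundle has rank $12>\dim P$. Hence there is a tubular neighborhood $P\times\DD^{12}$ on which the product framing agrees stably with the framing of $\R^{22}$. Let $V_0$ be the closure of its complement in $S^{22}$, and let $V_1:=P\times\DD^{12}$. Choose interior disks
\[
i_0:\DD^{22}\longrightarrow V_0,\qquad i_1=(i_1',i_1''):\DD^{22}\longrightarrow P\times\DD^{12},
\]
and let $V=V_0\#V_1$ be the corresponding connected sum. Its boundary consists of two copies of $P\times Y$ with $Y=S^{11}$. The product trivialization extends stably over $V_0$ and over $V_1$. It then extends over $V$, because a complex trivialization extends over any one--handle. By lemma \ref{glue} the manifold $P'$ has a model $N'$.

We claim that $P'\cong S^1\times S^{31}$ if $i_1$ is suitably oriented. Let ${\mathcal H}$ be the $33$--manifold obtained from $P\times\DD^{23}$ by attaching $P\times[0,1]\times\DD^{22}$ to the boundary $P\times S^{22}$ by the maps
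\[
(x,0,v)\longmapsto(x,i_0(v))\in P\times V_0,\qquad
(x,1,v)\longmapsto\big(i_1'(v),(x,i_1''(v))\big)\in P\times V_1 .
\]
Exchange the two factors $P$ in $P\times V_1=P\times P\times\DD^{12}$. The second map then becomes $(x,1,v)\mapsto(x,i_1(v))$. This shows that $\partial{\mathcal H}$ is $P\times V$ with the identification (\ref{swap}), that is, $\partial{\mathcal H}=P'$. Composing $i_1$ with a reflection if necessary, we make ${\mathcal H}$ orientable.

Up to homotopy, ${\mathcal H}$ is $P$ with a cylinder $P\times[0,1]$ attached, by the identity at one end and by a constant map at the other. This is a cone over $P$ with its apex identified with a point of the base. Hence ${\mathcal H}\simeq S^1$. The handles of ${\mathcal H}$ have index at most $11$, so $\pi_1(\partial{\mathcal H})\to\pi_1({\mathcal H})=\Z$ is an isomorphism.

Remove from ${\mathcal H}$ the interior of a tubular neighborhood $S^1\times\DD^{32}$ of a generating circle. Both boundary components of the remainder carry its fundamental group. Excision and duality in the universal cover show that the remainder is an $h$--cobordism. The Whitehead group of $\Z$ vanishes, so it is a product by the $s$--cobordism theorem, see \cite{Milnor}. This proves the claim.

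Now let $P_1=S^1\times S^{31}$, with the model $N'$. The stable trivialization of $TP_1\otimes\C$ which comes from $N'$ differs from one which extends over $\DD^2\times S^{31}$ by a map from $S^1\times S^{31}$ to the stable unitary group $\mathrm U$. Changing the first trivialization by a power of the map $N'\to S^1$, we make this difference trivial on $S^1$. Changing the second by a map which factors through $S^{31}$, we make it trivial on $S^{31}$. It is then null homotopic, since $\pi_{32}(\mathrm U)=0$.

We may therefore apply lemma \ref{glue} to $P_1$, with $Y$ a point and $V$ the disjoint union of two copies of $\DD^2\times S^{31}$. The resulting manifold is
\[
\big(S^1\times\DD^2\,\cup\,\DD^2\times S^1\big)\times S^{31}\times S^{31}=S^3\times S^{31}\times S^{31}.
\]
\qed

\section{Embedding into a given contact manifold}\label{embedding}

In this section $(N,\alpha,K,\nu)$ is a model for a manifold $P$ of dimension $d$, with Reeb flow $\Phi_t$. We assume
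\[
n\ge4d+5,\qquad k:=n-d,
\]
and we construct Legendrians diffeomorphic to $P\times S^k$. The three theorems are the case $P=S^3\times S^{31}\times S^{31}$, $d=65$. The versions of theorems \ref{once} and \ref{never} for $n\ge45$ are the case $P=P_0$. We will use the absence of chords in the form
\begin{equation}\label{free}
\Phi_t(x)=\Phi_{t'}(x')\mbox{ with }x,x'\in P\quad\Longrightarrow\quad t=t',\ x=x'.
\end{equation}
Fix a relatively compact open neighborhood $N_1$ of $K$. Let $B^{2k}_\eps\subset\R^{2k}$ be the open ball of radius $\eps$, with the form $\kappa=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$.

\begin{lemma}\label{darboux}
For small $\eps$ the contact manifold $(N_1\times B^{2k}_\eps,\ker(\alpha+\kappa))$ embeds into every contact manifold of dimension $2n+1$.
\end{lemma}
{\bf Proof:}\\
Choose an embedding $a=(a_1,\ldots,a_n):N\to\R^n$ by Whitney's theorem. The forms $da_j$ span $T^*N$, so $\alpha=\sum b_j\,da_j$ with smooth functions $b_j$. Then $(a,b,0)$ embeds $N$ into $\R^{2n+1}$ and pulls $dz+\sum p_j\,dq_j$ back to $\alpha$. The symplectic normal bundle is stably trivial by condition (3). Its real rank is $2k>\dim N$, so it is trivial.

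A neighborhood of a contact submanifold is determined by its contact structure and its conformal symplectic normal bundle \cite[Theorem 2.5.15]{Geiges}. Applying this near the closure of $N_1$, we embed $N_1\times B^{2k}_\eps$ into a bounded part of $\R^{2n+1}$. After a contact dilation the image fits into any Darboux chart.\qed

Recall the Whitney sphere $j:S^k\to\R^{2k}$, a Lagrangian immersion which we may scale to lie in any given ball. It has one transverse double point, the common image of the two poles $v_\pm$. We have $j^*\kappa=-dz$ for a function $z$ on $S^k$ with $z(v_+)>z(v_-)$.

\subsection{Proof of theorem \ref{once}}
The Reeb flow of $\alpha+\kappa$ is $\Phi_t\times\mathrm{Id}$. The map
\[
P\times S^k\longrightarrow N_1\times B^{2k}_\eps,\qquad(x,v)\longmapsto\big(\Phi_{z(v)}(x),\,j(v)\big)
\]
is a Legendrian immersion. Suppose that the flow takes the image of $(x,v)$ to the image of $(x',v')$ in time $T\ge0$. Then $j(v)=j(v')$, and (\ref{free}) gives $x=x'$ and $T=z(v')-z(v)$. So the map is an embedding, and its image $\LL$ has chords of length $z(v_+)-z(v_-)$ and of no other length.

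All trajectories through $\LL$ stay in the compact set $K\times j(S^k)$. Embed $N_1\times B^{2k}_\eps$ into $M$ by lemma \ref{darboux}. With a partition of unity we find a contact form for $\xi$ which equals $\alpha+\kappa$ near this compact set. It has the same trajectories through $\LL$.\qed

\subsection{Proof of theorem \ref{convex}}
We repeat the proof of lemma \ref{darboux} for the form $r\alpha$ on $(0,\infty)\times N$, using the symplectic neighborhood theorem. This gives a symplectic embedding of
\[
\big((\tfrac12,2)\times N_1\times B^{2k-2}_{\eps'},\ d(r\alpha+\kappa)\big)
\]
into a bounded part of $\R^{2n}$, for some $\eps'>0$. After multiplying the symplectic form by a small constant we regard this manifold as an open subset of $\C P^n$. Take a small Whitney sphere $v\mapsto(r(v),t(v),b(v))$ centered at $(1,0,0)$ in $(\R^2\times\R^{2k-2},dr\wedge dt+d\kappa)$. Then
\[
\iota:P\times S^k\longrightarrow\C P^n,\qquad\iota(x,v)=\big(r(v),\Phi_{t(v)}(x),b(v)\big)
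\]
is a Lagrangian immersion. By (\ref{free}) its only double points are $\iota(x,v_+)=\iota(x,v_-)$.

Since $P\times S^k=\Sigma^n$ is simply connected, $\iota$ has a horizontal lift along the Hopf fibration $S^{2n+1}\to\C P^n$. The lifts of $(x,v_\pm)$ differ by the holonomy around a meridian of the Whitney sphere. This meridian encloses a small nonzero area, so the holonomy is nontrivial. The lift is therefore an embedded Legendrian $\LL$.

Choose a function $H\ge0$ on $\C P^n$ which equals $r$ near the compact set of all points $(r(v),x,b(v))$ with $x\in K$, $v\in S^k$. On this set its Hamiltonian flow is $\Phi_{ct}$ in the factor $N_1$, for a constant $c\neq0$. We regard $H$ as a function on the sphere. The Reeb field of $\lambda_0/(1+\eps H)$ is the contact vector field with Hamiltonian $1+\eps H$, and it projects to the Hamiltonian vector field of $\eps H$. By (\ref{free}), a chord of length $T$ satisfies $t(v)+c\eps T=t(v')$ for some $v,v'\in S^k$. Hence
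\[
T\le\frac{\max t-\min t}{|c|\,\eps}.
\]
\qed

\subsection{Proof of theorem \ref{never}}
We need the following result of M.~S.~Borman, Y.~Eliashberg and E.~Murphy \cite[Corollary 1.4]{BEM}.

\begin{theorem}\label{BEM}
Let $(M,\xi)$ be a connected overtwisted contact manifold and $(Q,\zeta)$ an open contact manifold of the same dimension. Let $f:Q\to M$ be a smooth embedding. Assume that $df$ is homotopic, through fiberwise isomorphisms covering $f$, to one which takes $\zeta$ to $\xi$ and preserves the conformal symplectic structures. Then $f$ is isotopic to a contact embedding.
\end{theorem}

Let $U$ be a thin open disk bundle in $T^*S^k$, with canonical form $\lambda_{\rm can}$. Extend $j$ to a symplectic immersion $J:U\to B^{2k}_\eps$. Choose $b:S^k\to[0,1]$ with $b=0$ near $v_-$ and $b=1$ near $v_+$, and regard it as a function on $U$. If $U$ is thin enough then $J(v)=J(v')$ with $v\ne v'$ implies $\{b(v),b(v')\}=\{0,1\}$.

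By condition (2) there is a compactly supported vector field on $N_1$ on which $d\nu$ is positive along $K$. After rescaling it, its flow $\psi_t$ satisfies $\psi_1(N_2)\cap N_2=\emptyset$ for some open set $N_2$ with $K\subset N_2\subset N_1$. Put $Q:=N_2\times U$, with the contact form $\alpha+\lambda_{\rm can}$, and consider the local diffeomorphisms
\[
f_t:Q\longrightarrow N_1\times B^{2k}_\eps,\qquad f_t(x,v)=\big(\psi_{t\,b(v)}(x),J(v)\big),\qquad0\le t\le1 .
\]
By our choices $f_1$ is injective, so it is an embedding. The map $f_0$ pulls $\alpha+\kappa$ back to $\alpha+J^*\kappa$. This form has the same differential and the same Reeb field as $\alpha+\lambda_{\rm can}$. Thus $df_0$ becomes a contact isomorphism after a shear along the Reeb direction. Transporting along the homotopy $f_t$, we see that $df_1$ is homotopic to a contact isomorphism too.

We compose $f_1$ with the embedding of lemma \ref{darboux} and apply theorem \ref{BEM}. We obtain a contact embedding of $Q$ into $M$. The Reeb flow on $Q$ is $\Phi_t\times\mathrm{Id}$, so the Legendrian $\LL=P\times S^k\subset Q$ has no chords. Its trajectories stay in the compact set $K\times S^k$. Any contact form for $\xi$ which equals $\alpha+\lambda_{\rm can}$ near this set has the required property.\qed

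\end{document}
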